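# Dimers, parabolic sheaves and Galois groups of Schubert problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use honeycomb dimer configurations on the cylinder to decide when a classical or quantum Schubert problem on a Grassmannian, with two arbitrary and any number of special conditions, has the full symmetric group as its Galois group. In particular, every simple Schubert problem does. For arbitrary conditions we show that a doubly transitive Galois group is always the full symmetric group. Hence no Schubert problem on a Grassmannian with at least three solutions has an alternating Galois group.

## 1. Dimer configurations and frozen interfaces

Quantum Kostka numbers count dimer configurations on a cylinder with a prescribed number of horizontal dimers in each row, and the count is unchanged when the rows are permuted; see Korff [Ko]. The same numbers count rational curves in a Grassmannian. Here we use the dimer picture to find out which permutations of these curves arise when the defining flags are moved around loops (Theorem 1). We then treat arbitrary Schubert conditions (Theorem 2).

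Fix integers $0<k<n$ and set $k'=n-k$. An *interface* is a weakly decreasing integer sequence $\kappa=(\kappa_i)_{i\in\mathbb Z}$ with $\kappa_{i+k}=\kappa_i-k'$. Put $|\kappa|=\kappa_1+\dots+\kappa_k$. A partition in the $k\times k'$ box extends uniquely to an interface. For such a partition $\nu$ and $d\ge0$, let $\nu[d]_i=\nu_{i-d}+d$.

Write $\kappa\prec\tau$ if $\kappa_i\le\tau_i\le\kappa_{i-1}$ for all $i$. The residues $\kappa_i-i$ modulo $n$ mark the $k$ dimers on a cut around the cylinder. A pair $\kappa\prec\tau$ describes one lattice row, containing $|\tau|-|\kappa|$ horizontal dimers.

Fix partitions $\mu,\nu$ in the box, a degree $d$ and a height $r$. For $a\in\mathbb Z_{\ge0}^r$ let $\Gamma_a$ be the set of configurations
$$\mu=\kappa^0\prec\kappa^1\prec\dots\prec\kappa^r=\nu[d],\qquad |\kappa^t|-|\kappa^{t-1}|=a_t .$$
This set is empty if some $a_t>k'$. Otherwise the quantum Pieri rule [Ber, Po, Ko] gives
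$$|\Gamma_a|=\text{coefficient of }q^d\sigma_\nu\text{ in }\sigma_\mu*\sigma_{(a_1)}*\dots*\sigma_{(a_r)} .\tag{1}$$

Now fix a partition $\lambda$ with $r$ positive parts and $\Gamma_\lambda\neq\emptyset$. Every configuration of height $r$ satisfies
$$\kappa^t_i\le\bar\kappa^t_i:=\min(\mu_{i-t},\nu[d]_i).\tag{2}$$
The interfaces $\bar\kappa^t$ themselves form a configuration. Denote its row numbers by $\rho=(\rho_1,\dots,\rho_r)$.

Call the level $t$ *frozen* if $\lambda_1+\dots+\lambda_t=\rho_1+\dots+\rho_t$. The frozen levels $0=t_0<\dots<t_m=r$ cut the rows into *bands* $I_l=\{t_{l-1}+1,\dots,t_l\}$. Call $a$ *adapted* if it has the same sum as $\lambda$ on each band. For such $a$, the inequality (2) is an equality at every frozen level, so
$$|\Gamma_a|=\gamma_1(a)\cdots\gamma_m(a).\tag{3}$$
Here $\gamma_l(a)$ counts the configurations from $\bar\kappa^{t_{l-1}}$ to $\bar\kappa^{t_l}$ with row numbers $a|_{I_l}$. Set $c_l=\gamma_l(\lambda)$, and let $e_i$ denote the unit vectors.

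**Proposition 1.**

(i) The vector $\rho$ is weakly decreasing and $|\Gamma_\rho|=1$.

(ii) If $i\ne j$ lie in the same band $I_l$, then $\gamma_l(\lambda+e_i-e_j)>0$.

*Proof.* Fix the two neighbours $\kappa^-,\kappa^+$ of an inner interface $\kappa$. Its entries $\kappa_1,\dots,\kappa_k$ range independently over the intervals $[\alpha_i,\beta_i]$, where
$$\alpha_i=\max(\kappa^-_i,\kappa^+_{i+1}),\qquad \beta_i=\min(\kappa^-_{i-1},\kappa^+_i).$$
Summing $\alpha_i+\beta_{i+1}=\kappa^-_i+\kappa^+_{i+1}$ over a period gives $|\alpha|+|\beta|=|\kappa^-|+|\kappa^+|$. Thus the Bender–Knuth reflection $\kappa\mapsto\alpha+\beta-\kappa$ exchanges two adjacent row numbers. Moreover, the possible values of $|\kappa|$ fill an interval. We may therefore permute the rows, and we may transfer a dimer from a fuller row to an emptier one.

If $\rho$ were not weakly decreasing, sorting it would violate (2). Equality in (2) at every level determines the configuration. This proves (i).

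At the inner levels of $I_l$, the partial sums of $\lambda|_{I_l}$ are strictly smaller than those of $\rho|_{I_l}$. Hence $(\lambda+e_i-e_j)|_{I_l}$, once sorted, is dominated by $\rho|_{I_l}$. It is therefore reached from $\rho|_{I_l}$ by permutations and transfers within the band. ∎

Dominance criteria of this kind are known for cylindric tableaux; compare with [WZZ].

## 2. Galois groups of Schubert problems

The study of Galois groups in enumerative geometry goes back to Jordan and was revived by Harris [Ha]; see [SY] for a survey. Vakil [Va] gave a criterion for the group of a Schubert problem to contain the alternating group. It was used in [BMS] to treat all problems on $\mathrm{Gr}(2,n)$, but it cannot tell the alternating group from the symmetric group.

The computations of Leykin and Sottile [LS] led to the conjecture that the group is fully symmetric for every *simple* problem, that is, one in which all but at most two conditions have codimension one. Liao and Rybnikov [LR] obtain at least the alternating group in many such cases. Sottile and White [SW] proved double transitivity for classical problems with only special (one-row) conditions.

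Fix distinct points $p_1,\dots,p_s\in\mathbb P^1$. A *Schubert problem of degree $d$* consists of partitions $\xi^1,\dots,\xi^s$ in the $k\times k'$ box with $\sum|\xi^j|=kk'+nd$. Let $B$ be the variety of $s$-tuples $F=(F^1,\dots,F^s)$ of complete flags in $\mathbb C^n$. A *solution* for $F$ is a map $f:\mathbb P^1\to\mathrm{Gr}(k,n)$ of degree $d$ such that each $f(p_j)$ lies in the Schubert cell of $\xi^j$ with respect to $F^j$. The classical case is $d=0$.

The space of maps of degree $d$ is smooth and irreducible of dimension $kk'+nd$ [St]. So the pairs $(F,f)$ form a smooth irreducible variety $Y^\circ$ of dimension $\dim B$. For general $F$ the number $c$ of solutions is the coefficient of $q^d$ times the point class in $\sigma_{\xi^1}*\dots*\sigma_{\xi^s}$ [Ber]. Assume $c>0$. The *Galois group* $G\subset S_c$ is the monodromy group of $Y^\circ\to B$, and it is transitive.

Let $\nu^\vee$ be the complement of $\nu$ in the box.

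**Theorem 1 (Galois groups from dimers).** Consider the problem of degree $d$ with conditions $\mu,\nu^\vee,(\lambda_1),\dots,(\lambda_r)$, so that $c=|\Gamma_\lambda|=c_1\cdots c_m$.

(i) The solutions are the leaves of a $G$-invariant rooted tree in which every vertex of depth $l-1$ has $c_l$ children. The stabiliser of such a vertex induces the full symmetric group on its children.

(ii) If at most one $c_l$ exceeds $1$, then $G=S_c$. Otherwise $G$ is imprimitive.

**Corollary 1.** One has $G=S_c$ for every simple Schubert problem of any degree, and for every classical problem with only special conditions.

*Proof.* Let $\lambda=(1^r)$. If $\rho_1=1$, then $\rho=\lambda$ and $c=1$. If $\rho_1\ge2$, then no inner level is frozen, since $\rho$ is weakly decreasing.

In the second case $d=0$, $\mu=\nu^\vee=\emptyset$, and $\rho$ consists of $k$ parts equal to $k'$, followed by zeros. An inner frozen level $t$ forces $\lambda_1=\dots=\lambda_t=k'$. So every band but the last is a single row and has $c_l=1$. ∎

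**Example.** The second statement fails in positive degree. On $\mathrm{Gr}(4,9)$ take $d=2$, $\mu=\nu^\vee=\emptyset$ and $\lambda=(5^4,4^2,3^2,1^4)$. Then $\rho=(5^6,2^4,0^2)$, and the positive frozen levels are $1,2,3,4,8,12$. The last two bands contribute the ordinary Kostka numbers $K_{(5,5,2,2),(4,4,3,3)}=2$ and $K_{(2,2),(1^4)}=2$. So $G$ acts imprimitively on four curves.

### 2.1 Linear sections in products of projective spaces

Let $Q\subset\prod_{j\in I}\mathbb P^{n-1}$ be closed and irreducible, and let $b\in\mathbb Z_{\ge0}^I$ satisfy $\sum b_j=\dim Q$. Write $\deg_bQ$ for the number of points of $Q\cap L$, where $L=\prod L_j$ and $L_j$ is a general linear subspace of codimension $b_j$. For $J\subset I$, let $Q_J$ be the projection of $Q$ to the factors in $J$, and put $b(J)=\sum_{j\in J}b_j$. Then
$$\dim Q_J=\max\{b(J):\deg_bQ>0\}.\tag{4}$$
Indeed, $\deg_bQ>0$ clearly forces $b(J)\le\dim Q_J$. Equality is attained by cutting first $Q_J$, and then a general fibre over it, down to points with general hyperplanes from suitable factors.

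**Lemma 1.** Suppose that all $b_j\ge1$, that $\deg_bQ>0$, and that $\deg_{b+e_i-e_j}Q>0$ for all $i\ne j$. Then the monodromy group of $Q\cap L$ is the full symmetric group.

*Proof.* Single out an index, called $1$, and set $b'=b-e_1$. Then
$$\dim Q_J>b'(J)\qquad\text{for all }J\ne\emptyset .\tag{5}$$
This follows from (4), applied to $b$ if $1\in J$, and to $b+e_j-e_1$ with $j\in J$ otherwise.

We claim that (5) makes a general section $D$ of type $b'$ irreducible; this form of Bertini's theorem is due to Debarre [De]. If $b'_j\ge1$, then $\dim Q_{\{j\}}\ge2$. So a general hyperplane section $Q'$ taken in the $j$th factor is irreducible [Jo, Thm 6.3]. Furthermore,
$$\dim Q'_J=\min(\dim Q_J,\ \dim Q_{J\cup\{j\}}-1).$$
Hence (5) holds for $Q'$ and $b'-e_j$, and the claim follows by induction. Thus $D$ is an irreducible curve, and $Q\cap L$ is its section by a general hyperplane in the first factor.

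Next we show that the points of $Q\cap L$ have distinct first coordinates. The variety of pairs $(x,L)$ with $x\in Q\cap L$ is irreducible. So we may choose a general $x\in Q$ first, and then general subspaces $L_i\ni x_i$.

Fix $j\neq1$. Replace $L_1$ by a general hyperplane of $L_1$ through $x_1$, and replace $L_j$ by a general subspace $L_j^+\supset L_j$ of dimension one more. This gives a general point of the incidence variety of type $b+e_1-e_j$. That variety dominates its parameter space by hypothesis, so the new intersection with $Q$ is a finite set $\Phi$.

The set $\Phi$ contains every $y\in Q\cap L$ with $y_1=x_1$. Given the data defining $\Phi$, the space $L_j$ is still a general hyperplane of $L_j^+$ through $x_j$. Therefore $y_j=x_j$ for every such $y$. As $j$ was arbitrary, $y=x$.

It follows that $D$ maps birationally onto a curve in $\mathbb P^{n-1}$. Harris's uniform position theorem [ACGH, III.1] states that the general hyperplane section of an irreducible complex projective curve has full symmetric monodromy. Moving the last hyperplane alone therefore produces every permutation. ∎

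### 2.2 Dimer numbers as multidegrees

*Proof of Theorem 1.* Place $\mu$ and $\nu^\vee$ at $0$ and $\infty$, and the special conditions at $p_1,\dots,p_r$. Pairs of opposite flags form the simply connected space $GL_n/T$, where $T$ is the diagonal torus. So we may fix opposite flags at $0$ and $\infty$ without changing $G$.

Let $Z$ be the variety of maps satisfying these two conditions. It is irreducible, because $GL_n\times^TZ$ is irreducible and $T$ is connected. Its dimension is $\lambda_1+\dots+\lambda_r$.

A point $f\in Z$ defines a quotient bundle of $\mathcal O^n$ with induced flags at $0$ and $\infty$. A bundle on $\mathbb P^1$ with flags at two points splits into line bundles compatibly with the flags [MT]. There are thus countably many isomorphism types, each occurring on a constructible subset of $Z$. One of them, say $W$, occurs throughout a dense open set $Z^\circ$. Put
$$\mathcal P=\{(f,\ell_1,\dots,\ell_r): f\in Z^\circ,\ \ell_j\subset f(p_j)\text{ a line}\}.$$
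Let $P_t\subset(\mathbb P^{n-1})^t$ be the closure of the image of $\mathcal P$ under $(\ell_1,\dots,\ell_t)$.

Fix $\ell_1,\dots,\ell_t$. The homomorphisms $\mathcal O^n\to W$ which respect both flags and kill $\ell_j$ at $p_j$ for $j\le t$ form a vector space. The maps $f\in Z^\circ$ with $\ell_j\subset f(p_j)$ for $j\le t$ are precisely the kernels of the members of a Zariski open subset of this space. Hence *every nonempty fibre of $\mathcal P\to P_t$ is irreducible*.

The condition $(a_j)$ says that $\mathbb P(f(p_j))$ meets a given linear space $L_j$ of codimension $k-1+a_j$. Since $c>0$, the map $\mathcal P\to P_r$ is generically finite. Its fibres are irreducible, so it is birational. By (1) we obtain
$$\deg_bP_r=|\Gamma_a|,\qquad b_j=k-1+a_j.\tag{6}$$
If some $b_j<k-1$, then $\deg_bP_r=0$, because $\ell_j$ can move in $L_j\cap\mathbb P(f(p_j))$. Now (2), (4) and (6) give
$$\dim P_t=t(k-1)+\rho_1+\dots+\rho_t.\tag{7}$$

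Let $Q_l$ be a general fibre of $P_{t_l}\to P_{t_{l-1}}$, regarded as a subvariety of the factors indexed by $I_l$. It is irreducible, since the corresponding fibre of $\mathcal P$ is irreducible and has dense image in it.

Let $a$ be adapted. By (7), general subspaces $L_1,\dots,L_{t_l}$ meet $P_{t_l}$ in a finite set, which lies in any prescribed dense open subset. For $l=0,\dots,m$ these finite sets form the levels of a monodromy-invariant tree. Each vertex of depth $l-1$ has $\delta_l(a)$ children, where $\delta_l(a)$ is the multidegree of $Q_l$ of type $(k-1+a_j)_{j\in I_l}$. Comparison with (3) and (6) yields
$$\delta_1(a)\cdots\delta_m(a)=\gamma_1(a)\cdots\gamma_m(a).$$

For $a=\rho$ the right-hand side is $1$, so every factor on both sides is $1$. Now take $a$ equal to $\rho$ outside $I_l$. It follows that $\delta_l=\gamma_l$, so the multidegrees of $Q_l$ are the dimer numbers of the $l$th band.

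By Proposition 1(ii), Lemma 1 applies to $Q_l$ with $b_j=k-1+\lambda_j$. Moving only the $L_j$ with $j\in I_l$ fixes all vertices of depth $l-1$ and realises every permutation of the children of a chosen one. This proves (i), and (ii) follows at once. ∎

## 3. Parabolic sheaves and double transitivity

An example of Derksen, recorded in [Va], has the group $S_4$ acting on six solutions. Further small groups were found in [Va, SW, MSW], and none of them is doubly transitive. This suggested a dichotomy: a Schubert Galois group is either fully symmetric or not doubly transitive; see [SW, SY]. We prove it for all conditions and all degrees.

**Theorem 2 (Dichotomy).** Let $G$ be the Galois group of a Schubert problem of degree $d\ge0$ on a Grassmannian, with $c\ge2$ solutions.

(i) The group $G$ is generated by involutions.

(ii) If $G$ is doubly transitive, then $G=S_c$.

In particular, $G\ne A_c$ for $c\geq3$.

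Sottile and White [SW] showed that every classical problem on $\mathrm{Gr}(2,n)$ or $\mathrm{Gr}(3,n)$ has a doubly transitive group. We obtain:

**Corollary 2.** All classical Schubert problems on $\mathrm{Gr}(2,n)$ and $\mathrm{Gr}(3,n)$ have $G=S_c$. So does every problem to which Vakil's criterion applies.

### 3.1 Solutions as subsheaves

Let $\mathcal X$ be the orbifold line with points of order $n$ at $p_1,\dots,p_s$. Vector bundles on $\mathcal X$ are bundles on $\mathbb P^1$ with an $n$-step filtration of the fibre at each $p_j$ [Bo]. We work with coherent sheaves on $\mathcal X$ and write $\mathrm{Ext}$ for $\mathrm{Ext}^1$. We use the following standard facts [GL, He, OS].

**(A)** One has $\mathrm{Ext}^2=0$ and $\mathrm{Ext}(A,A')^*=\mathrm{Hom}(A',A\otimes\omega)$, where $\omega$ is the canonical bundle. In particular, $\mathrm{Ext}(A,A')\to\mathrm{Ext}(N,C)$ is onto for every subsheaf $N$ of $A$ and every quotient $C$ of $A'$.

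**(B)** Deformations of sheaves are unobstructed. The deformations of a filtered sheaf map smoothly to the product of the deformations of its graded pieces.

**(C)** Call a family of sheaves $A$ over a smooth base *complete* if its Kodaira–Spencer maps are onto. The relative Quot scheme of a complete family has countably many components, each smooth over $\mathbb C$ and proper over the base. Its relative tangent complex at $N\subset A$ is $R\mathrm{Hom}(N,A/N)$.

By (C) and generic smoothness, a very general member $A$ of a complete family satisfies
$$\mathrm{Ext}(N,A/N)=0\qquad\text{for all }N\subset A.\tag{8}$$
Every subsheaf of such an $A$ extends along any small deformation of $A$.

For $F\in B$, let $E=E_F$ be the trivial bundle equipped with the flags $F^j$. This family is complete, because $H^1(\mathbb P^1,\mathcal O)=0$. A solution is a subbundle $V\subset E$ with the induced filtrations, and we write $W=E/V$. In this way $Y^\circ$ is a dense open subset of a component $Y$ of the relative Quot scheme.

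The variety $Y$ is smooth, and $\pi:Y\to B$ is proper of degree $c$, with
$$\ker d\pi=\mathrm{Hom}(V,W),\qquad \operatorname{coker}d\pi=\mathrm{Ext}(V,W).$$
By (B), the tangent space of $Y$ maps onto $\mathrm{Ext}(V,V)\oplus\mathrm{Ext}(W,W)$.

Since $B$ is simply connected, $G$ is generated by the conjugates of the local monodromies around the components $\Delta$ of the branch divisor. Choose a very general point $F\in\Delta$. The map $\pi$ is finite over a neighbourhood of $F$. At each point of the fibre it has the local form
$$(u,z)\mapsto(u^h,z),\tag{9}$$
where $\Delta$ is given by the vanishing of the first coordinate. The point contributes an $h$-cycle to the local monodromy. If $h\ge2$, then $\mathrm{Hom}(V,W)$ and $\mathrm{Ext}(V,W)$ are one-dimensional, and the image of $d\pi$ is $T_F\Delta$.

### 3.2 Ramification

**Lemma 2.** At every ramified point over $F$ one has $h=2$, and both $V$ and $W$ satisfy (8).

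*Proof.* Let $\phi$ span $\mathrm{Hom}(V,W)$. Put $N=\ker\phi$ and $C=\operatorname{coker}\phi$, and let $K\subset E$ be the preimage of $\operatorname{im}\phi$. We first show that
$$\mathrm{Ext}(N,C)=0.\tag{10}$$

The map $\phi$ identifies $S=V/N\ne0$ with $K/V$. So $K/N$ is a self-extension of $S$, that is, a first-order deformation. By (B) it extends to a family $\mathcal S$ over a disc with coordinate $x$. Set
$$M_t=\mathcal S/x(x-t)\mathcal S,\qquad\text{so that } M_0=K/N.$$
The subsheaves $xM_t$ and $(x-t)M_t$ have flat quotients. They equal $V/N$ for $t=0$ and are distinct for $t\ne0$.

By (B) and completeness, there is a path $E_t$ in our family which deforms the filtration $N\subset K\subset E$ with graded pieces $N,M_t,C$. The two subsheaves of $M_t$ lift to two distinct points of $Y$ in the same fibre, both close to $V$. By (9), they are unramified for small $t\ne0$. So either of them satisfies $\mathrm{Ext}(V_t,W_t)=0$. Since $N$ is a subsheaf of $V_t$ and $C$ is a quotient of $W_t$, (A) gives (10).

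Let $\theta$ be the Jacobian determinant of $\pi$. It is a local equation for the determinant of the complex $R\mathrm{Hom}(V,W)$. Its differential is therefore, up to a nonzero scalar, the cup product
$$(\dot V,\dot W)\longmapsto \phi\,\dot V-\dot W\phi\ \in\ \mathrm{Ext}(V,W),\tag{11}$$
where $\dot V\in\mathrm{Ext}(V,V)$ and $\dot W\in\mathrm{Ext}(W,W)$. By (A), the image of (11) is the sum of the images of $\mathrm{Ext}(V,S)$ and $\mathrm{Ext}(S,W)$. Its cokernel is thus $\mathrm{Ext}(N,C)=0$. So $d\theta\ne0$, and (9) forces $h=2$.

It follows that $d\theta$ is nonzero on $\ker d\pi=\mathbb C\phi$. Let $\eta\in\mathrm{Ext}(W,V)$ be the class of $E$. Along the tangent vector $\phi$, the classes $\dot V$ and $\dot W$ are $\eta\phi$ and $\phi\eta$, up to sign. Hence $\phi\eta\phi\ne0$, and each of the two terms in (11) is separately onto.

Consequently the tangent space of the divisor $\{\theta=0\}$ maps onto $\mathrm{Ext}(V,V)$, and also onto $\mathrm{Ext}(W,W)$. So the sheaves $V$, and likewise the sheaves $W$, form a complete family over a dense open part of this component of the ramification divisor. Our point is very general on that component, and (8) follows. ∎

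**Lemma 3.** If $G$ is doubly transitive, then there is only one ramified point over $F$.

*Proof.* Suppose that $V\ne\tilde V$ are both ramified. Now put
$$N=V\cap\tilde V,\qquad K=V+\tilde V,\qquad C=E/K.$$
By Lemma 2 and (9), the fibre product $Y\times_BY$ has the local equation
$$u^2=v^2\tag{12}$$
at $(V,\tilde V)$. The locus over $\Delta$ is $\{u=v=0\}$.

*The group $\mathrm{Ext}(N,C)$ is nonzero along $\{u=v=0\}$.* At both points the image of $d\pi$ is the tangent space of $\Delta$. So the two surjections from $\mathrm{Ext}(E,E)$ to $\mathrm{Ext}(V,E/V)$ and to $\mathrm{Ext}(\tilde V,E/\tilde V)$ have the same kernel. By duality there is a nonzero map $\psi:E\to E\otimes\omega$ which kills both $V$ and $\tilde V$, and whose image lies in both $V\otimes\omega$ and $\tilde V\otimes\omega$. It is a nonzero element of $\mathrm{Hom}(C,N\otimes\omega)=\mathrm{Ext}(N,C)^*$.

*A smooth stratum through $(V,\tilde V)$.* Let $\Sigma\subset Y\times_BY$ be the stratum through this point in the flattening stratification for $C$. It is a locally closed subscheme. It parametrises filtrations $N\subset K\subset E$ together with a splitting $K/N=(V/N)\oplus(\tilde V/N)$. By (B) and completeness, $\Sigma$ is smooth and maps smoothly to the deformations of the four sheaves $N$, $V/N$, $\tilde V/N$ and $C$. Since $F$ is general in $\Delta$, generic flatness shows that $\Sigma$ contains $\{u=v=0\}$ near our point.

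*The stratum has dimension $\dim B$.* Move the point $V$ along a path in $Y$ which leaves the ramification divisor. By Lemma 2, the subsheaf $N\subset V$ and the quotient $C$ of $W$ extend along this path. For small $t\ne0$ we have $\mathrm{Ext}(V_t,W_t)=0$, and hence $\mathrm{Ext}(N_t,C_t)=0$ by (A).

Lift the deformation $(N_t,C_t)$ to a path in $\Sigma$, keeping $V/N$ and $\tilde V/N$ constant. By the first step, this path leaves $\{u=v=0\}$. So the smooth germ of $\Sigma$ strictly contains a germ of dimension $\dim B-1$. By (12), its dimension is $\dim B$.

Finally, restrict to the open part of $B$ over which $\pi$ is finite, and hence flat. Every component of $Y\times_BY$ then dominates $B$. Double transitivity says that the complement of the diagonal is irreducible. The component of $\Sigma$ through $(V,\tilde V)$ is locally closed and dense in this complement, so it is open there. Thus the reduced fibre product is smooth at $(V,\tilde V)$, contradicting (12). ∎

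*Proof of Theorem 2.* By Lemma 2, each local monodromy is a product of disjoint transpositions, which proves (i). If $G$ is doubly transitive, each is a single transposition by Lemma 3. A transitive group generated by transpositions is $S_c$, which proves (ii). The group $A_c$ is doubly transitive for $c\ge4$, and $A_3$ contains no involution, so neither can occur. ∎

Several ingredients of this section come from earlier work. Stratifying pairs of solutions by their relative position is the method of Sottile and White [SW]. The passage from Schubert problems to subobjects of a general object, controlled by Hom and Ext, is due to Schofield [Sc], to Derksen, Schofield and Weyman [DSW] and, for parabolic bundles, to Belkale [Be]. The ramification divisor was studied for a different purpose in [BKR]. The additional step here is to read the local monodromy off the vanishing of $\mathrm{Ext}(N,C)$.

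Theorem 1 is parallel to Esterov's theorem on sparse polynomial systems [Es], with frozen interfaces in the role of square subsystems. We do not classify the groups which fail to be doubly transitive. For three or more arbitrary conditions, Theorem 2 reduces the inverse Galois problem of Schubert calculus on Grassmannians to that case.
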